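\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\proof}{\noindent{\sc Proof: }}
\newcommand{\qed}{{\sc Q.e.d.}\medskip}
\newcommand{\rmks}{\noindent{\sc Remarks:}}
\newcommand{\C}{\mathbb C}
\newcommand{\PSL}{{\rm PSL}(2,\C)}
\newcommand{\SL}{{\rm SL}(2,\C)}
\newcommand{\Mod}{{\rm Mod}}
\newcommand{\QF}{\mathcal Q}
\newcommand{\X}{\mathcal X}
\newcommand{\T}{\mathcal T}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}
\title{Simple displacement functions\\ and a duality of Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Displacement of simple curves}
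For an isometry $g$ of $\mathbb H^3$, write $d(g)=\inf_x d(x,gx)$. Delzant, Guichard, Labourie and Mozes \cite{DGLM} showed that the displacement function of an action of a hyperbolic group decides whether the orbit maps are quasi-isometric embeddings. In particular, it recognises the quasi-Fuchsian representations of a closed surface group. However, the applications behind their work, namely properness of the energy and of the mapping class group action \cite{Lab}, only involve simple closed curves.

Consider a hyperbolic surface or orientable $2$-orbifold of finite area, with holonomy $\rho_0$. We call a type-preserving representation $\rho$ of its fundamental group in $\PSL$ {\em simply displacing} if there is $c>0$ such that
$$
d(\rho(\gamma))\geqslant c\, d(\rho_0(\gamma))\quad\hbox{for every simple closed curve }\gamma .
$$
Conjectures of Bowditch \cite{Bow} and Goldman \cite{Gol} predict that such a representation is quasi-Fuchsian. Tan, Zhang and Zhang \cite{TZZ} recently proved Bowditch's conjecture for the once-punctured torus. The analogous statement fails in higher rank \cite{TW}.

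We have not been able to settle this conjecture for any further surface. We prove instead one of its predictions: two groups with proportional displacements on simple curves should be quasi-Fuchsian together. We show that this applies to two {\em incommensurable} families of Kleinian groups, and deduce an exact identity between volumes of hyperbolic $3$-manifolds and $3$-orbifolds.

\subsection{The duality}
Let $\Sigma$ be the sphere with five marked points, $\Mod$ its orientation preserving mapping class group and $\T$ its Teichm\"uller space. A {\em simple curve} is a simple closed curve with two marked points on one side and three on the other. Viewing the marked points as cusps, or as cone points of angle $\pi$, gives two groups
$$
\Gamma=\langle x_1,\ldots,x_5\mid x_1\cdots x_5\rangle,\qquad
\Gamma'=\Gamma/\langle\!\langle x_1^2,\ldots,x_5^2\rangle\!\rangle .
$$
Let $\X$ be the space of conjugacy classes of representations $\Gamma\to\PSL$ for which the images of the $x_i$ have lifts of trace $2$ with product $-I$. Let $\X'$ be the space of conjugacy classes of representations $\Gamma'\to\PSL$ which send each $x_i$ to an element of order two.

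The quasi-Fuchsian representations form connected open subsets $\QF\subset\X$ and $\QF'\subset\X'$ \cite{Mar}. The conformal boundary gives $\Mod$-equivariant biholomorphisms $Q:\T\times\overline\T\to\QF$ and $Q':\T\times\overline\T\to\QF'$, where the Teichm\"uller space of the orbifold is identified with $\T$ \cite{BG}.

\begin{theorem}\label{main}
There is a $\Mod$-equivariant homeomorphism $\Delta:\X\to\X'$ such that, for $\rho\in\X$ and $\sigma=\Delta(\rho)$,
\begin{enumerate}
\item $d(\rho(\gamma))=2\,d(\sigma(\gamma))$ for every simple curve $\gamma$,
\item $\rho$ is quasi-Fuchsian if and only if $\sigma$ is,
\item in that case their conformal boundaries agree: $\Delta\circ Q=Q'$.
\end{enumerate}
\end{theorem}

For $\varphi\in\Mod$, let $M_\varphi$ be the mapping torus of $\varphi$ on the punctured sphere. It is the complement of a closed $5$-braid in $S^2\times S^1$. Let $O_\varphi$ be the closed orbifold $S^2\times S^1$ with cone angle $\pi$ along this braid. Both are hyperbolic when $\varphi$ is pseudo-Anosov \cite{ThII}.

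\begin{theorem}\label{volume}
For every pseudo-Anosov $\varphi\in\Mod$,
$$
{\rm Vol}(M_\varphi)=4\,{\rm Vol}(O_\varphi),
$$
and $M_\varphi$ and $O_\varphi$ have the same invariant trace field.
\end{theorem}

\rmks
\begin{itemize}
\item {\em No covering explains these statements.} Indeed $M_\varphi$ has cusps while $O_\varphi$ is compact, and the Euler characteristics of the fibres are in ratio $6$. Displacements of non-simple curves are not proportional either, as $x_1x_2^{-1}$ shows.
\item {\em The whole boundary of quasi-Fuchsian space is transported.} Since $\Delta$ is a homeomorphism, it matches the algebraic limits of quasi-Fuchsian groups on the two sides.
\item {\em The conjecture of Bowditch and Goldman holds on $\X$ if and only if it holds on $\X'$.}
\end{itemize}

The map $\Delta$ is an instance of Katz's middle convolution \cite{Katz}, and we claim no novelty for its construction. For four points this operation was studied by Boalch \cite{Boa}, Dettweiler and Reiter \cite{DR} and Reiter \cite{Rei}. Fan and Whang \cite{FW} obtain related isomorphisms of character varieties from Stokes matrices. What we believe to be new is that $\Delta$ respects three-dimensional hyperbolic geometry, although it is not induced by a homomorphism. The continuity argument of Section \ref{sec:qf} follows the one by which Bowditch \cite{Bow} showed that quasi-Fuchsian space is a component of his set. The forms of Section \ref{sec:vol} come from Penner \cite{Pen} and Fock and Goncharov \cite{FG}, and Lemma \ref{ham} is a version of Wolpert's duality between twists and lengths \cite{Wol}.

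We leave open the question we started from: is every simply displacing point of $\X$ quasi-Fuchsian?

\tableofcontents

\section{Five parabolics and five half-turns with proportional displacements}

\subsection{Stokes matrices}
Let $S$ be an upper triangular $n\times n$ matrix with ones on the diagonal and entries $s_{ij}$ above it. Let $C=S^{-1}S^t$. For $\epsilon=\pm1$, define on $\C^n$
$$
B_\epsilon(x,y)=x^t(S+\epsilon S^t)y,\qquad r_i^\epsilon(x)=x-B_\epsilon(e_i,x)e_i .
$$
The radical of $B_\epsilon$ is $\ker(1+\epsilon C)$, and it is fixed by the $r_i^\epsilon$. We recall the identity of Killing and Coxeter.

\begin{lemma}\label{KC}
We have $r_1^\epsilon\cdots r_n^\epsilon=-\epsilon C$.
\end{lemma}
\proof Let $y=r_1^\epsilon\cdots r_n^\epsilon(x)$. Since $r_i^\epsilon$ only changes the $i$-th coordinate,
$$
y_i=x_i-(1+\epsilon)x_i-\epsilon\sum_{j<i}s_{ji}x_j-\sum_{j>i}s_{ij}y_j .
$$
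This reads $Sy=-\epsilon S^tx$. \qed

Now take $n=5$. Let $\mathcal S$ be the set of those $S$ for which $C^2=1$ and $S-S^t$ has rank $2$. The group $\{\pm1\}^5$ acts on $\mathcal S$ by diagonal conjugation.

\begin{proposition}\label{stokes}
Both $\X$ and $\X'$ are homeomorphic to $\mathcal S/\{\pm1\}^5$.
\end{proposition}
\proof Every element of $\SL$ of trace $2$ has the form
$$
T_v(x)=x-\det(v,x)\,v,
$$
where $v\in\C^2$ is unique up to sign. A point of $\X$ thus gives vectors $v_i$ with $T_{v_1}\cdots T_{v_5}=-I$. They span $\C^2$, since otherwise the product would fix a non-zero vector. Put
$$
s_{ij}=\det(v_i,v_j),\qquad i<j .
$$
The map $e_i\mapsto v_i$ identifies $\C^5/\ker(1-C)$ with $\C^2$, the form $B_{-1}$ with $\det$, and $r_i^{-1}$ (the case $\epsilon=-1$) with $T_{v_i}$. By Lemma \ref{KC}, the product is $-I$ exactly when $(1-C)(1+C)=0$. Hence $S\in\mathcal S$. Conversely, the same quotient shows that every $S\in\mathcal S$ comes from such vectors, unique up to $\SL$.

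Next, equip $\mathfrak{sl}(2,\C)$ with the form $(u,u')=-\tr(uu')$. An element of order two in $\PSL$ is represented by a traceless matrix $u$ with $(u,u)=2$, unique up to sign. Moreover ${\rm Ad}\,u=-R_u$, where $R_u(x)=x-(u,x)u$. A point of $\X'$ thus gives vectors $u_i$ with $R_{u_1}\cdots R_{u_5}=-I$, and these again span. Put
$$
s_{ij}=(u_i,u_j),\qquad i<j .
$$
Now $e_i\mapsto u_i$ identifies $\C^5/\ker(1+C)$ with $\mathfrak{sl}(2,\C)$, and the product of the reflections is induced by $-C$. It equals $-I$ exactly when $C^2=1$. In that case the ranks of $S\pm S^t=S(1\pm C)$ add up to $5$. So $S+S^t$ has rank $3$ if and only if $S-S^t$ has rank $2$. We obtain the same set $\mathcal S$, and $S$ determines the $u_i$ up to the orthogonal group $\{\pm1\}\times\PSL$.

In both cases $S$ depends continuously on the representation, up to signs. Conversely, choosing a basis among the vectors expresses the representation locally as a holomorphic function of $S$. \qed

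We define $\Delta:\X\to\X'$ by composing these identifications. It is biholomorphic near quasi-Fuchsian points of either side, where no $v_i$ vanishes. It commutes with all field automorphisms of $\C$, since the formulas have rational coefficients.

\subsection{Braids and simple curves}
\begin{lemma}\label{braid}
The map $\Delta$ is $\Mod$-equivariant. If $\sigma=\Delta(\rho)$ and $\gamma$ is a simple curve, then $\tr^2\rho(\gamma)=\tr^2\sigma(\gamma^2)$.
\end{lemma}
\proof The group $\Mod$ is generated by the half twists, which act on tuples by $(g_i,g_{i+1})\mapsto(g_ig_{i+1}g_i^{-1},g_i)$. Put $s=s_{i,i+1}$. On both sides, and up to signs, this replaces the vectors $(e_i,e_{i+1})$ by $(e_{i+1}-se_i,e_i)$. For both values of $\epsilon$ the new $(i,i+1)$ entry is $-s$, and the other entries change by the same linear rule. This gives equivariance.

All simple curves lie in one orbit, so we may assume $\gamma=x_1x_2$. Then
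$$
\tr(T_{v_1}T_{v_2})=2-s_{12}^2,\qquad \tr\big((u_1u_2)^2\big)=s_{12}^2-2 .
$$
The lemma follows. \qed

This proves the first item of Theorem \ref{main}.

\subsection{Two pentagons}
\begin{lemma}\label{pent}
There is a Fuchsian $\rho_0\in\QF$ such that $\sigma_0=\Delta(\rho_0)$ is a Fuchsian point of $\QF'$.
\end{lemma}
\proof Let $\alpha_i$, $i\in\mathbb Z/5$, be the reflections in the sides of the regular right-angled pentagon. Then $\sigma_0(x_i)=\alpha_{i-1}\alpha_i$ is the holonomy of the doubled pentagon. For suitable signs, $s_{ij}$ is twice the hyperbolic cosine of the distance between the $i$-th and $j$-th vertices. With $\nu=(1+\sqrt5)/2$, this is $2\nu$ for adjacent vertices and $2\nu^2$ otherwise.

The same matrix is given by the vectors
$$
v_j=r\big(\cos(j\pi/5),\sin(j\pi/5)\big),\qquad r^2\sin(\pi/5)=2\nu .
$$
They therefore define $\rho_0=\Delta^{-1}(\sigma_0)$. The points $[v_j]$ are the vertices of a regular ideal pentagon; let $\beta_i$ be the reflections in its sides. In a real unimodular basis where $v_i=(1,0)$, the map $T_{v_i}$ is $z\mapsto z-1$. The two neighbours of the vertex $\infty$ are then at distance $2\nu^2/(2\nu)^2=1/2$ on the real line. Hence $\rho_0(x_i)=(\beta_{i-1}\beta_i)^{\pm1}$, and by symmetry the exponent does not depend on $i$.

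The exponent $-1$ would make $\rho_0(x_1\cdots x_5)$ a non-empty reduced word in the free product of the groups $\langle\beta_i\rangle$, which is impossible. So $\rho_0$ is the holonomy of the doubled ideal pentagon. \qed

\section{The duality preserves quasi-Fuchsian groups}\label{sec:qf}

We measure simple displacement against $\rho_0$ and $\sigma_0$. By Lemma \ref{braid}, $\rho$ is simply displacing if and only if $\Delta(\rho)$ is.

\subsection{Displacement on the boundary of quasi-Fuchsian space}
\begin{lemma}\label{boundary}
A point of the closure of $\QF$, or of $\QF'$, is quasi-Fuchsian if and only if it is simply displacing.
\end{lemma}
\proof A quasiconformal conjugacy changes displacements by a bounded factor, which gives one implication.

Conversely, let $\rho$ be a point of the closure which is not quasi-Fuchsian. It is discrete and faithful \cite{Jor}. Choose a torsion-free normal subgroup of finite index, corresponding to a surface $F$ with deck group $H$. Let $N$ be the associated hyperbolic $3$-manifold. By Bonahon's theorem \cite{Bon}, $N$ is homeomorphic to $F\times\mathbb R$, and one of its two sides carries an accidental parabolic or a degenerate end. Otherwise $\rho$ would be quasiconformally stable \cite{Mar}, hence quasi-Fuchsian.

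The parabolic curves and ending laminations of that side form a non-empty geodesic lamination of $F$, all of whose components are unrealisable. The group $H$ acts by isometries of $N$ preserving the orientations of $N$ and $F$. It therefore preserves each side, and preserves this lamination. By averaging, the lamination supports a non-zero $H$-invariant transverse measure $\mu$.

By Brock's theorem \cite{Bro}, length in $N$ extends to a continuous function on the measured laminations of $F$, and this function vanishes at $\mu$. Being $H$-invariant, $\mu$ is the lift of a measured lamination of $\Sigma$. So it is a limit of weighted lifts of simple curves $\gamma_n$. The lift of $\gamma_n$ has length $|H|\,d(\rho(\gamma_n))$ in $N$, and the same formula holds for the Fuchsian structure, in which $\mu$ has positive length. Thus the ratio of the two displacements of $\gamma_n$ tends to zero. \qed

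\begin{proposition}\label{qf}
We have $\Delta(\QF)=\QF'$.
\end{proposition}
\proof The set $\QF\cap\Delta^{-1}(\QF')$ is open, and it is non-empty by Lemma \ref{pent}. Let $\rho\in\QF$ lie in its closure. Then $\Delta(\rho)$ is simply displacing and lies in the closure of $\QF'$. By Lemma \ref{boundary}, it belongs to $\QF'$. As $\QF$ is connected, $\Delta(\QF)\subset\QF'$. The other inclusion is proved in the same way. \qed

\subsection{Conformal boundaries}
\begin{proposition}
We have $\Delta\circ Q=Q'$.
\end{proposition}
\proof The map $\Phi=Q'^{-1}\circ\Delta\circ Q$ is a biholomorphism of $\T\times\overline\T$, so it preserves the Kobayashi norm. By Royden's theorem \cite{Roy,EK}, this norm is the maximum of the Teichm\"uller norms of the two factors, and each of these is strictly convex. The maximal convex subsets of its unit sphere are therefore products of a point of one unit sphere with the other unit ball. It follows that the differential of $\Phi$ preserves or exchanges the two factors. By connectedness, $\Phi$ has the form $(f(Y),g(Z))$ or $(f(Z),g(Y))$.

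Here $f$ and $g$ are automorphisms of $\T$, holomorphic in the first case and antiholomorphic in the second. By \cite{Roy,EK} they are induced by mapping classes, which reverse the orientation in the second case. They commute with $\Mod$ by Lemma \ref{braid}. A mapping class commuting with all Dehn twists preserves the orientation and fixes every simple curve, so it acts trivially on $\T$. Hence $\Phi$ is the identity. \qed

This completes the proof of Theorem \ref{main}.

\section{The duality divides volumes by four}\label{sec:vol}

We first express the volume of a mapping torus as the value of a cocycle on $\Mod$. We then show that the cocycles of the two sides are proportional up to a coboundary. In Paragraph \ref{par:coch} and Lemma \ref{ham}, the pair $(\Gamma,\QF)$ may be replaced by $(\Gamma',\QF')$. Afterwards, the objects attached to the second pair carry a prime.

\subsection{The volume cocycle}\label{par:coch}
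Let $\Xi$ be the set of marked points of the universal cover: the cusps, or the lifts of the cone points. Let $C_*$ be the complex of real oriented chains of the full simplex on $\Xi$, taken modulo $\Gamma$. The universal cover together with $\Xi$ is contractible, and simplices of positive dimension have finite stabilisers. Hence $C_*$ has the homology of $S^2$. Every ideal triangulation of $\Sigma$ gives a cycle representing the fundamental class. These facts remain true if free orbits are added to $\Xi$.

A point $\rho\in\QF$ defines an equivariant injection $\xi:\Xi\to\C P^1$, its {\em framing}. It sends a cusp to its parabolic fixed point. It sends a cone point to the fixed point of its half-turn in the upper component of the domain of discontinuity.

Given a holomorphic family of such representations, choose locally a vector on the line $\xi(p)$ for one point $p$ of each orbit, and translate it by $\rho(\Gamma)$. This gives vectors $w_p\in\C^2$ for all $p\in\Xi$, defined up to fourth roots of unity. For $p\neq q$, put $\lambda_{pq}=\det(w_p,w_q)\neq0$.

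For non-vanishing holomorphic functions $f$ and $g$, let
$$
\omega(f,g)=\dlog f\wedge\dlog g,\qquad
\eta(f,g)=\log|f|\,{\rm d}\arg g-\log|g|\,{\rm d}\arg f .
$$
Both symbols are antisymmetric, bimultiplicative and insensitive to roots of unity, and ${\rm d}\eta={\rm Im}\,\omega$. Writing $\{\,,\}$ for either one, we obtain a form-valued $2$-cochain on $C_*$,
$$
\{pqr\}=\{\lambda_{pq},\lambda_{qr}\}+\{\lambda_{qr},\lambda_{rp}\}+\{\lambda_{rp},\lambda_{pq}\},
$$
which we still call $\omega$ or $\eta$. Let $\vol$ be the $3$-cocycle which assigns to four points of $\Xi$ the signed volume of the ideal tetrahedron spanned by their framings.

\begin{lemma}\label{coch}
The values of $\omega$ and $\eta$ on a cycle do not depend on the choice of the $w_p$. Moreover $\omega\circ\partial=0$ and, for a suitable orientation of $\mathbb H^3$, $\eta\circ\partial={\rm d}\vol$.
\end{lemma}
\proof Multiply each $w_p$ by a function $f_p$ depending only on the orbit of $p$. Then $\{pqr\}$ changes by the coboundary of
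$$
(p,q)\mapsto\{f_p/f_q,\lambda_{pq}\}+\{f_p,f_q\}.
$$
This proves the first assertion.

For four points, put $a=\lambda_{01}\lambda_{23}$, $b=\lambda_{02}\lambda_{13}$ and $c=\lambda_{03}\lambda_{12}$. Then $b=a+c$, and $z=a/b$ is their cross ratio. Expanding gives
$$
\{123\}-\{023\}+\{013\}-\{012\}=\{a,b\}+\{b,c\}+\{c,a\}=-\{z,1-z\}.
$$
Now $\omega(z,1-z)=0$, while $\eta(z,1-z)$ is the differential of the Bloch--Wigner function, that is, of the signed volume. \qed

Fix a fundamental cycle $\zeta$. By Lemma \ref{coch}, $\Omega=\omega(\zeta)$ is a holomorphic $2$-form on $\QF$ which does not depend on $\zeta$. It is therefore $\Mod$-invariant. Also $\theta=\eta(\zeta)$ is a real $1$-form on $\QF$ with ${\rm d}\theta={\rm Im}\,\Omega$.

For $\varphi\in\Mod$, choose a $3$-chain $c$ with $\partial c=\varphi^{-1}\zeta-\zeta$, and put $V_\varphi=\vol(c)$. This function on $\QF$ does not depend on $c$, because $H_3(C_*)=0$. Evaluating a cochain at $\varphi\rho$ on a chain amounts to evaluating it at $\rho$ on the image of that chain by $\varphi^{-1}$. Hence
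\begin{equation}\label{cocycle}
{\rm d}V_\varphi=\varphi^*\theta-\theta,\qquad V_{\varphi\psi}=V_\varphi\circ\psi+V_\psi .
\end{equation}

\subsection{Twists}
Let $\gamma=x_1x_2$. Write locally the eigenvalues of $\rho(\gamma)$ as $\pm e^{L/2}$ and $\pm e^{-L/2}$, with ${\rm Re}\,L>0$. Let $A\in\mathfrak{sl}(2,\C)$ act by $1/2$ on the first eigenline and by $-1/2$ on the second. Conjugating $\rho(x_1)$ and $\rho(x_2)$ by $e^{tA}$, while keeping the other generators, defines a local flow on $\QF$. Let $\mathbf t$ be its generator.

\begin{lemma}\label{ham}
We have $\iota_{\mathbf t}\Omega=\kappa\,{\rm d}L$, where $\kappa=\pm1/2$ is the same for $\Gamma$ and $\Gamma'$.
\end{lemma}
\proof Put two new vertices $a$ and $b$ on $\gamma$. In each disc bounded by $\gamma$, join the marked points by a path, and join each of them to $a$ and to $b$. This gives a triangulation, and a fundamental cycle $\zeta_1$ in which $a$ and $b$ contribute two free orbits.

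Assign vectors $w_a$ and $w_b$ to these orbits. For generic vectors, the finitely many determinants occurring in a homology from $\zeta$ to $\zeta_1$ are non-zero, so $\omega(\zeta_1)=\Omega$. By continuity, this holds whenever the determinants along the edges of $\zeta_1$ are non-zero.

Consider the lift of $\gamma$ which separates the region stabilised by $\langle x_1,x_2\rangle$, called {\em inner}, from the region stabilised by $\langle x_3,x_4,x_5\rangle$. Call its vertices $\ldots,\gamma^{-1}b,a,b,\gamma a,\ldots$, and take $w_a$ and $w_b$ in the first and second eigenlines of $\rho(\gamma)$. This is allowed, since a loxodromic fixed point is never the framing of a marked point.

Lift the flow by multiplying the vectors of the inner marked points by $e^{tA}$, and keeping $w_a$, $w_b$ and the outer vectors fixed. Every triangle has a lift with a vertex at $a$ or $b$. The outer triangles do not move. For an inner triangle, applying $e^{-tA}$ shows that the motion amounts to multiplying $w_a$ by $e^{-t/2}$ and $w_b$ by $e^{t/2}$.

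Now, contracting $\omega(pqr)$ with the scaling of $w_p$ at unit rate gives $\dlog\lambda_{pq}-\dlog\lambda_{rp}$. These terms telescope over the inner triangles at $a$, and over those at $b$. Up to a common sign, which only depends on the orientation of $\Sigma$, the two sums are
$$
\dlog\lambda_{a,b}-\dlog\lambda_{\gamma^{-1}b,a}=-\tfrac12{\rm d}L,\qquad
\dlog\lambda_{b,\gamma a}-\dlog\lambda_{a,b}=\tfrac12{\rm d}L .
$$
Weighting them by $-1/2$ and $1/2$ gives the result. \qed

\begin{proposition}\label{four}
We have $\Omega=4\Delta^*\Omega'$.
\end{proposition}
\proof We first compare the two flows. Let $C_2$ be the matrix $C$ associated with the upper left $2\times2$ block of $S$. By Lemma \ref{KC}, $T_{v_1}T_{v_2}$ acts in the basis $(v_1,v_2)$ by $C_2$, and ${\rm Ad}\,\sigma(\gamma)$ acts on the plane with basis $(u_1,u_2)$ by $-C_2$. Let $J$ act by $1$ on the expanding eigenline of $C_2$ and by $-1$ on the other.

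The first flow transforms $(v_1,v_2)$ by $e^{tJ/2}$. The second one acts through the adjoint representation, and transforms $(u_1,u_2)$ by $e^{tJ}$. Both fix $s_{12}$ and the entries $s_{ij}$ with $i\geqslant3$. Both transform each pair $(s_{1j},s_{2j})$, $j\geqslant 3$, by the corresponding linear rule. Thus $\Delta_*\mathbf t=\frac12\mathbf t'$.

Lemma \ref{braid} gives ${\rm d}L=2\Delta^*{\rm d}L'$. By Lemma \ref{ham},
$$
\iota_{\mathbf t}\Delta^*\Omega'=\tfrac12\kappa\,\Delta^*{\rm d}L'=\tfrac14\iota_{\mathbf t}\Omega .
$$
Therefore the $\Mod$-invariant form $\Omega-4\Delta^*\Omega'$ is killed by all the translates of $\mathbf t$.

The contractions of $\Omega$ with these translates are, up to the factor $\kappa$, the differentials of the complex lengths of the simple curves. The curves $x_ix_j$ are simple, and their traces $2-s_{ij}^2$ determine a point of $\X$ up to finitely many choices. So these differentials span the cotangent space at a generic point. At such a point the translates of $\mathbf t$ span the tangent space, and the proposition follows. \qed

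\subsection{Comparing the two cocycles}
By Proposition \ref{four}, the form $\Theta=\theta-4\Delta^*\theta'$ is closed. Since $\QF$ is simply connected, $\Theta={\rm d}P$ for some function $P$ on $\QF$.

\begin{proposition}\label{cob}
For every $\varphi\in\Mod$, we have on $\QF$
$$
V_\varphi-4V'_\varphi\circ\Delta=P\circ\varphi-P .
$$
\end{proposition}
\proof By the first equation in (\ref{cocycle}) and the equivariance of $\Delta$, the difference of the two sides is a constant $k(\varphi)$. By the second equation, $k:\Mod\to\mathbb R$ is a homomorphism. But $\Mod$ is generated by four conjugate half twists whose product has order five. Hence $k=0$. \qed

\subsection{Proof of Theorem \ref{volume}}
Let $\varphi$ be pseudo-Anosov and let $Y\in\T$. By Thurston's theorem \cite{ThII,McM}, a subsequence of $\rho_n=Q(\varphi^{-n}Y,\varphi^nY)$ converges to a point $\rho_\infty$ fixed by $\varphi$. This point is the restriction to the fibre of the holonomy of $M_\varphi$, and its limit set is the whole sphere. We pass to this subsequence.

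\subsubsection{The dual fixed point}
The point $\sigma_\infty=\Delta(\rho_\infty)$ is fixed by $\varphi$. By Proposition \ref{qf} it is a limit of quasi-Fuchsian representations, so it is discrete and faithful. It extends to the orbifold group $\Gamma'\rtimes\mathbb Z$ of $O_\varphi$. The extension is discrete, because its image normalises a non-elementary discrete group. It is faithful, because $\Gamma'$ has trivial centre and $\varphi$ has infinite order in ${\rm Out}(\Gamma')$.

As $\Gamma'\rtimes\mathbb Z$ is virtually the group of a closed aspherical $3$-manifold, the image is a uniform lattice. By Mostow rigidity, the extension is the holonomy of $O_\varphi$, up to orientation. In particular it contains no parabolic, so distinct half-turns of $\sigma_\infty(\Gamma')$ have no common fixed point in $\C P^1$.

\subsubsection{Passing to the limit}
Choose a path $(Y_s)_{0\leqslant s\leqslant1}$ from $Y$ to $\varphi Y$ in $\T$. Then $s\mapsto Q(\varphi^{-n}Y_s,\varphi^nY_s)$ is a path in $\QF$ from $\rho_n$ to $\varphi\rho_n$. Its points are $K$-quasiconformally conjugate to $\rho_n$, with $K$ independent of $n$ and $s$. Any limit of such points is quasiconformally conjugate to $\rho_\infty$, hence equal to it by Sullivan's rigidity theorem \cite{Sul}. So these paths converge uniformly to $\rho_\infty$.

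The space $\X$ is smooth at the irreducible point $\rho_\infty$. On a small ball $U$ around it, each of the five half-turns of the dual representation has two fixed points, which vary holomorphically. This gives finitely many branches of framings. Each of our paths uses a single branch, and after extraction they all use the same one. Since the paths join $\rho_n$ to $\varphi\rho_n$, the limiting framing of $\sigma_\infty$ is $\varphi$-invariant. It is thus equivariant under $\Gamma'\rtimes\mathbb Z$.

The framings of $\rho_\infty$ and $\sigma_\infty$ are injective. After shrinking $U$, the formulas defining $\Theta$, $V_\varphi$ and $V'_\varphi\circ\Delta$ therefore extend analytically to $U$ with this branch. The extension of $\Theta$ is closed, because it is closed on a non-empty open subset. So it has a continuous primitive on $U$, and its integral along our paths tends to zero. That integral is $P(\varphi\rho_n)-P(\rho_n)$. Proposition \ref{cob} now gives
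\begin{equation}\label{limit}
V_\varphi(\rho_\infty)=4V'_\varphi(\sigma_\infty).
\end{equation}

\subsubsection{Volumes}
Take for $\zeta$ an ideal triangulation of $\Sigma$, and connect it to $\varphi^{-1}\zeta$ by flips. The layered tetrahedra form an ideal triangulation of $M_\varphi$, and they provide the chain $c$ on both sides. Each of $V_\varphi(\rho_\infty)$ and $V'_\varphi(\sigma_\infty)$ is then the total signed volume of these tetrahedra, straightened using a representation of $\pi_1(M_\varphi)$ and an equivariant choice of fixed points for the cusps.

Such a sum is the volume of the representation \cite{Dun,Fra}. For the holonomy of $M_\varphi$, it equals $\pm{\rm Vol}(M_\varphi)$. For a representation factoring through the holonomy of a closed filling, it equals the volume of the filling up to sign: the tetrahedra spin around the core geodesics \cite[Section 2.5]{Dun}. For the orbifold filling $O_\varphi$, one applies this in a finite manifold cover. Equation (\ref{limit}) therefore gives
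$$
{\rm Vol}(M_\varphi)=4\,{\rm Vol}(O_\varphi).
$$

\subsubsection{Trace fields}
The invariant trace field of a lattice is generated by the squares of the traces of its elements. So an automorphism of $\C$ fixes this field pointwise exactly when it preserves the conjugacy class of the holonomy. For $M_\varphi$ and $O_\varphi$, this is the same as preserving the conjugacy class of the restriction to the fibre, because the fibre group is normal and has trivial centraliser in $\PSL$.

Since $\Delta$ is a bijection commuting with the automorphisms of $\C$, the same automorphisms fix $\rho_\infty$ and $\sigma_\infty$. Hence the two number fields coincide. \qed

\end{document}
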